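\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\cB{\mathcal{B}}\newcommand\cC{\mathcal{C}}\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}\newcommand\cM{\mathcal{M}}\newcommand\cN{\mathcal{N}}
\newcommand\cP{\mathcal{P}}\newcommand\cU{\mathcal{U}}\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}\newcommand\cX{\mathcal{X}}\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}\newcommand\oh{\mathcal{O}}
\newcommand\bA{\mathbb{A}}\newcommand\CC{\mathbb{C}}\newcommand\GG{\mathbb{G}}
\newcommand\PP{\mathbb{P}}\newcommand\QQ{\mathbb{Q}}\newcommand\ZZ{\mathbb{Z}}
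\newcommand\Spec{\operatorname{Spec}}\newcommand\Coh{\operatorname{Coh}}
\newcommand\GL{\operatorname{GL}}\newcommand\ST{\overline{\mathrm{ST}}}
\newcommand\Bas{\operatorname{Bas}}

\title{The universal good moduli space of an Artin stack}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14D23; Secondary 14L24, 14D20}
\keywords{Artin stacks, good moduli spaces, \'etale slices, deformations}

\begin{document}
\begin{abstract}
We show that the local good moduli spaces of an Artin stack with affine diagonal always glue. The result is a canonical Deligne--Mumford stack, with a modular description, through which every \'etale chart with a good moduli space factors. It contains the good moduli space of every locally closed substack that has one, and it algebraizes formal good moduli spaces. We use it to characterize the points near which a good moduli space exists Zariski-locally, and to prove that proper good moduli spaces deform in families.
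\end{abstract}

\maketitle

\section{Introduction}

This paper is about constructing moduli spaces by gluing local quotients. There are three main results: (1) the local quotients of an Artin stack always glue to one canonical moduli object, with no stability condition and no valuative hypothesis; (2) necessary and sufficient conditions are found for a good moduli space to exist Zariski-locally at a point; and (3) a proper good moduli space in one fiber of a family of stacks deforms to the nearby fibers.

In \cite{local}, Alper proposed to build good moduli spaces in two steps: first construct them near points with linearly reductive stabilizer, and then glue. He carried out the first step formally locally. He also observed that it can fail Zariski-locally, and left open which condition makes it succeed. The \'etale-local form of the first step is now a theorem of Alper, Hall and Rydh \cite{ahr1,ahr2}, extended with Halpern-Leistner to non-closed points and to certain cohomologically affine substacks \cite{ahhr}. The second step has been treated as a condition on the stack. Sufficient conditions appear in \cite[Theorem 1.3]{local} and \cite{afs}, and Alper, Halpern-Leistner and Heinloth found necessary and sufficient ones \cite{ahh}. Most natural moduli stacks have no good moduli space, so one first passes to an open substack of semistable objects.

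We show that the patches glue without any such condition, provided that one allows an \'etale change of the stack and lets the moduli space have finite stabilizers. Throughout, $S$ is an excellent, separated, noetherian scheme with finitely many residue characteristics, for instance a variety or the spectrum of an excellent local ring. We let $\cX$ be an Artin stack, locally of finite type over $S$, with affine diagonal.

\begin{thm}\label{main}
There is a canonical diagram
$$\cX \xleftarrow{\ u\ } \cX^\sharp \xrightarrow{\ \Phi\ } \cM_\cX$$
in which $u$ is \'etale and representable, $\Phi$ is a relative good moduli space, and $\cM_\cX$ is a Deligne--Mumford stack, locally of finite type over $S$, with quasi-affine diagonal. It has the following properties.
\begin{enumerate}[\upshape (i)]
\item Over an algebraically closed field $K$, the points of $\cM_\cX$ are classified by pairs $(x,H)$, where $x\in\cX(K)$ and $H$ is an open linearly reductive subgroup of the stabilizer $G_x$. The automorphism group of $(x,H)$ is $N_{G_x}(H)/H$.
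\item If $\cW\to\cX$ is \'etale and representable and $\cW\to W$ is a good moduli space, then $\cW\cong W\times_{\cM_\cX}\cX^\sharp$ over $\cX$, for an essentially unique morphism $W\to\cM_\cX$. This morphism is \'etale.
\item If a locally closed (resp.\ open) substack $\cZ\subseteq\cX$ has a good moduli space $Z$, then $Z$ is a locally closed (resp.\ open) substack of $\cM_\cX$. The formal good moduli space of $\cX$ along $\cZ$ is the completion of $\cM_\cX$ along $Z$.
\item If $\cX$ is of finite type over $S$, then so is $\cM_\cX$.
\end{enumerate}
\end{thm}

We call $\cM_\cX$ the \emph{universal good moduli space} of $\cX$. By (i), it is an algebraic space when the stabilizers of $\cX$ are connected. Its stack structure cannot be avoided in general: a closed substack with a good moduli space need not have an \'etale neighborhood with one (Example \ref{no_tubular}). In Section \ref{basins} we define $\cM_\cX$ by a moduli problem that makes no reference to charts. It parametrizes certain stacks unramified over $\cX$, which we call \emph{basins}; they play the role of S-equivalence classes.

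The stack $\cM_\cX$ is rarely separated, since it contains all GIT quotients at once. For $[\bA^4/\GG_m]$ with weights $(1,1,-1,-1)$, it consists of the quadric cone and its two small resolutions, glued along the complement of the vertex. For the stack of coherent sheaves on a projective scheme in characteristic $0$, it is an algebraic space whose points are all sheaves with semisimple endomorphism algebra. It contains, as open subspaces, the Altman--Kleiman space of simple sheaves \cite{ak} and the moduli spaces of semistable sheaves for all polarizations. Local GIT quotients have been glued before in the presence of a stability notion, for instance analytically by Dervan and Naumann \cite{dn}.

In Section \ref{zariski} we answer the question on Zariski-local existence. We call a point \emph{polystable} if it is closed in its fiber over the good moduli space. A set of points of $\cM_\cX$ is \emph{independent} if, informally, their basins embed in $\cX$ and are pairwise disjoint (Definition \ref{independent}). The test stacks $\Theta_R$ and $\ST_R$ are recalled in Section \ref{notation}.

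\begin{thm}\label{local_thm}
Let $\xi\in|\cX|$ have linearly reductive stabilizer, and let $m\in|\cM_\cX|$ be the point given by $\xi$ and its full stabilizer. Let $\cX_\xi\subseteq|\cX|$ be the set of generizations of $\xi$.
\begin{enumerate}[\upshape (i)]
\item The point $\xi$ is a polystable point of an open substack with a good moduli space if and only if the set of generizations of $m$ is independent.
\item It is a polystable point of an open substack with a \emph{separated} good moduli space if and only if the following holds. For every discrete valuation ring $R$, every morphism from $\Theta_R\smallsetminus0$ or $\ST_R\smallsetminus0$ to $\cX$ with image in $\cX_\xi$ extends over $0$ with image in $\cX_\xi$.
\end{enumerate}
\end{thm}

Part (ii) localizes the criterion of \cite{ahh} at a point. The set $\cX_\xi$ is usually not a substack, so that criterion does not apply to it.

Our main application, proved in Section \ref{deformation}, is that properness of a moduli space propagates from a single fiber. A subscript $0$ denotes restriction to a closed subscheme $S_0\subseteq S$. We call an open substack \emph{convex} if, whenever two of its points have opposite filtrations with the same associated graded point, it contains that point too (Definition \ref{convex}).

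\begin{thm}\label{deform_thm}
Suppose that $S$ is affine, and let $\cU_0\subseteq\cX_0$ be an open substack with a good moduli space that is proper over $S_0$.
\begin{enumerate}[\upshape (i)]
\item After replacing $S$ by an affine \'etale neighborhood of $S_0$, the inclusion $\cU_0\to\cX_0$ extends to an \'etale representable morphism $\cU\to\cX$ such that $\cU$ has a good moduli space proper over $S$. Any two such extensions agree over a further \'etale neighborhood.
\item If $\cX$ is S-complete and $\cU_0$ is convex, then $\cU\to\cX$ is an open immersion over a neighborhood of $S_0$.
\end{enumerate}
\end{thm}

No flatness is assumed, and nothing is assumed about stability or boundedness away from $S_0$. In particular, a moduli space deforms even when the stability condition that defines it does not.

\begin{cor}\label{sheaves}
Suppose that $S$ is a $\QQ$-scheme. Let $Y\to S$ be a proper morphism, $s\in S$ a closed point, and $L$ an ample line bundle on the fiber $Y_s$ alone. Over an \'etale neighborhood of $s$, the stack of Gieseker $L$-semistable sheaves on $Y_s$ with a given Hilbert polynomial extends to an open substack of $\Coh(Y/S)$ with a proper good moduli space.
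\end{cor}

Theorems \ref{main}--\ref{deform_thm} hold in all characteristics. They concern linearly reductive stabilizers, and we make no claim about adequate moduli spaces.

\section{Notation}\label{notation}

We keep the hypotheses on $S$ and $\cX$. The letter $K$ denotes an algebraically closed field over $S$. Test schemes $T$ are locally noetherian, and $\cX_T=\cX\times_ST$.

\subsection*{Good moduli spaces}
A good moduli space is a quasi-compact, quasi-separated morphism $\phi\colon\cY\to T$ to a quasi-separated algebraic space such that $\phi_*$ is exact on quasi-coherent sheaves and $\oh_T=\phi_*\oh_\cY$. We always require in addition that $T$ be locally noetherian and that $\phi$ be of finite type with affine diagonal. This is automatic if $\cY$ is locally of finite type over $S$ with affine diagonal. A morphism to a Deligne--Mumford stack is a relative good moduli space if it becomes a good moduli space on an \'etale atlas. We use the following facts, for which see \cite[Sections 4, 6, 9 and 12]{good}.

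\begin{enumerate}[(G1)]
\item The morphism $\phi$ is surjective and universally closed, has geometrically connected fibers, and is universal for maps to algebraic spaces. The notion is stable under base change and \'etale local on $T$. If $\cY$ is locally of finite type over $S$, so is $T$. If $\cP\to\cY$ is affine and of finite type, then $\cP$ has a good moduli space affine over $T$, which is a closed subspace of $T$ if $\cP$ is a closed substack.
\item Each fiber has a unique closed point, called \emph{polystable}. This notion is compatible with base change. The polystable point of a geometric fiber has linearly reductive stabilizer, of larger dimension than that of any other point of the fiber. As $\phi$ is closed, an open substack containing the polystable point over $t$ contains the preimage of a neighborhood of $t$. Likewise, the generizations of that point are the points lying over generizations of $t$.
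\end{enumerate}

\subsection*{Charts}
A \emph{chart} of $\cX$ is an \'etale representable morphism $f\colon\cW\to\cX$ such that $\cW$ has an affine good moduli space $W$. We rely on two known theorems.

\begin{thm}[\cite{ahr1,ahr2,ahhr}]\label{slice}
Let $x\in\cX(K)$ and let $H\subseteq G_x$ be an open linearly reductive subgroup. There are a chart $f\colon\cW\to\cX$, a polystable point $w\in\cW(K)$, and an isomorphism $f(w)\cong x$ carrying $G_w$ onto $H$. If $H=G_x$, one can take $f$ to be an isomorphism over the residual gerbe of $x$.
\end{thm}

\begin{proof}
We explain how to extract this form from \cite{ahhr}. Let $\xi\in|\cX|$ be the image of $x$ and $\cG_\xi$ its residual gerbe. Shrink $\cX$ so that it is quasi-compact and the stabilizer dimension is constant on $\overline{\{\xi\}}$. If $H=G_x$, put $\cW_0=\cG_\xi$. Otherwise, $x$ and $H$ are defined over a finite separable extension $\kappa$ of $\kappa(\xi)$, and we put $\cW_0=B_\kappa H$, which is finite \'etale over $\cG_\xi$.

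By \cite[Theorems 1.4 and 1.6]{ahhr}, $\cW_0\to\cG_\xi$ is the restriction of an \'etale morphism $\cW'\to\cX$ with $\cW'=[\Spec A/\GL_n]$ cohomologically affine. This uses the hypothesis on residue characteristics. By \cite[Theorem 1.5]{ahhr}, some \'etale neighborhood $\cW\to\cW'$ of $\cW_0$ is affine over $\cX$. It is then affine over $\cW'$, so it is a chart. The stabilizer dimension is constant on the closed set $f^{-1}(\overline{\{\xi\}})$, so the points of this set are polystable by (G2).
\end{proof}

\begin{thm}[Luna's fundamental lemma; {\cite[Theorem 3.14]{ahr2}}, see also \cite{quotient,rydh}]\label{luna}
Let $\cY\to T$ be a good moduli space, $q\colon\cP\to\cY$ an affine \'etale morphism, and $\cP\to P$ its good moduli space. Suppose that $p\in|\cP|$ and $q(p)$ are polystable and that $q$ is stabilizer preserving at $p$. Then the image of $p$ has an open neighborhood $P'\subseteq P$ such that $P'\to T$ is \'etale and $\cP\times_PP'\cong\cY\times_TP'$.
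\end{thm}

\subsection*{Unramified morphisms}
A representable unramified morphism $j$ of locally noetherian stacks is smooth-locally a closed immersion, and so has a coherent conormal sheaf $\cC_j$. If $j$ is a closed immersion with ideal $\cI$ followed by a representable \'etale morphism, then $\cC_j=\cI/\cI^2$. For a base change $j'$ of $j$, the pullback of $\cC_j$ surjects onto $\cC_{j'}$, and this map is an isomorphism if the base change is flat.

\subsection*{Valuative conditions}
Let $\Theta=[\bA^1/\GG_m]$. For a discrete valuation ring $R$ with uniformizer $\varpi$ and fraction field $L$, let
$$\ST_R=[\Spec (R[\sigma,\tau]/(\sigma\tau-\varpi))/\GG_m],$$
where $\sigma$ and $\tau$ have weights $1$ and $-1$. Both $\Theta_R$ and $\ST_R$ have good moduli space $\Spec R$ and a unique closed point $0$, whose stabilizer is $\GG_m$. We have
$$\Theta_R\smallsetminus0=\Theta_L\cup_{\Spec L}\Spec R,\qquad \ST_R\smallsetminus0=\Spec R\cup_{\Spec L}\Spec R.$$
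Following \cite{ahh}, $\cX$ is \emph{S-complete} if every morphism $\ST_R\smallsetminus0\to\cX$ extends uniquely to $\ST_R$. We use two standard facts.

\begin{enumerate}[(V1)]
\item If $\cY\to T$ is a good moduli space and $y\in\cY(K)$, there is a morphism $\Theta_K\to\cY$ sending $1$ to $y$ and $0$ to the polystable point of its fiber. This is the Hilbert--Mumford criterion \cite[Section 3]{ahh}.
\item Let $\cV$ be a quasi-separated stack of finite type over $S$, let $F$ be a field finitely generated over a residue field of $S$, and suppose that $y\in\cV(F)$ specializes to $v\in|\cV|$. Then there is a complete discrete valuation ring $R$, with algebraically closed residue field and fraction field $L\supseteq F$, such that $y_L$ extends to a morphism $\Spec R\to\cV$ sending the closed point to $v$. To see this, lift the generization to an atlas and apply \cite[II.7.1.7]{ega}.
\end{enumerate}

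\section{The moduli stack of basins}\label{basins}

In this section we construct $\cM_\cX$ and prove Theorem \ref{main}(i) and (ii).

\subsection*{Setup}

\begin{defn}
A \emph{prebasin} of $\cX$ over an $S$-scheme $T$ is a representable unramified morphism $j=(g,\phi)\colon\cY\to\cX\times_ST$ such that $\phi\colon\cY\to T$ is a good moduli space. It is a \emph{basin} if $\phi^*\phi_*\cC_j\to\cC_j$ is surjective. We write $\Bas_\cX(T)$ for the groupoid of basins over $T$ and their isomorphisms over $\cX_T$.
\end{defn}

Both notions are stable under base change and \'etale local on $T$. Let $t\in T(K)$ and let $y\in\cY_t(K)$ be polystable. The quotient $G_{g(y)}/G_y$ is a subscheme of a fiber of $j$, so it is \'etale over $K$. Thus $G_y$ is an open linearly reductive subgroup of $G_{g(y)}$. We call $(g(y),G_y)$ the \emph{type} of $\cY$ at $t$.

\begin{lem}\label{basic}
For a prebasin, $j$ is affine. A chart $f\colon\cW\to\cX$ is affine, and $\cW$ is a basin over $W$.
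\end{lem}

\begin{proof}
Assume that $T$ is affine. A smooth morphism $V\to\cX_T$ from an affine scheme is affine, because $\cX_T$ has affine diagonal. Hence the algebraic space $\cY\times_{\cX_T}V$ is affine over $\cY$. It is thus cohomologically affine, and so affine by Serre's criterion \cite[Proposition 3.3]{good}. The same argument applies to $f$.

The morphism $\cW\to\cX\times_SW$ is the graph $\cW\to\cW\times_SW$ followed by an \'etale morphism. The graph is a closed immersion whose ideal is generated by the global functions $a\otimes1-1\otimes a$, for $a\in\Gamma(W,\oh_W)$.
\end{proof}

By descent of affine morphisms, $\Bas_\cX$ is a stack for the \'etale topology.

\subsection*{Mapping a prebasin to a chart}

\begin{lem}\label{sections}
Let $\cY\to T$ be a good moduli space, with $T$ a scheme. Let $q\colon\cP\to\cY$ be affine and \'etale, with good moduli space $P$. The functor sending a $T$-scheme $T'$ to the set of $\cY$-morphisms $\cY_{T'}\to\cP$ is represented by an open subscheme $P^\circ\subseteq P$ that is \'etale over $T$. For $t\in T(K)$, evaluation at the polystable point $y$ of $\cY_t$ identifies $P^\circ_t(K)$ with the set of points of $\cP_t$ over $y$ at which $q$ is stabilizer preserving.
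\end{lem}

\begin{proof}
Let $P^\circ$ be the largest open subscheme of $P$ that is \'etale over $T$ and whose preimage $\cP^\circ$ maps isomorphically to $\cY\times_TP^\circ$. Suppose that $q(p)$ is polystable and that $q$ is stabilizer preserving at $p$. Since $q$ has discrete fibers, $p$ is polystable. So $p\in\cP^\circ$ by Theorem \ref{luna}.

A $\cY$-morphism $\cY_{T'}\to\cP$ sends every polystable point to such a point $p$, because $\cY_{T'}\to\cY$ is stabilizer preserving and $q$ is representable. By (G2), it factors through $\cP^\circ$. It is therefore the same as a $T$-morphism $\cY_{T'}\to P^\circ$, or equivalently a $T$-morphism $T'\to P^\circ$. The last assertion follows from the first paragraph and the equality $\cP^\circ=\cY\times_TP^\circ$.
\end{proof}

The next proof uses Zariski's Main Theorem as in \cite[Proposition 6.7]{quotient}.

\begin{lem}\label{closed}
Let $\cY\to T$ and $\cY'\to T$ be good moduli spaces, with $T$ a scheme, and let $h\colon\cY\to\cY'$ be a representable unramified $T$-morphism. Let $t\in T(K)$. Then $h$ is a closed immersion over a neighborhood of $t$ if and only if it sends the polystable point $y$ of $\cY_t$ to the polystable point $y'$ of $\cY'_t$ and induces an isomorphism $G_y\cong G_{y'}$.
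\end{lem}

\begin{proof}
Necessity is clear. For sufficiency, assume that $T$ is affine. Then $h$ is affine, as in Lemma \ref{basic}. By \cite[Th\'eor\`eme 16.5]{lmb}, $\cY$ is open in the spectrum $\overline\cY$ of a coherent $\oh_{\cY'}$-subalgebra of $h_*\oh_\cY$. The global sections of this subalgebra are $\Gamma(T,\oh_T)$, so $\overline\cY\to T$ is a good moduli space. As $\overline\cY\to\cY'$ is finite, $y$ is closed in $\overline\cY_t$. By (G2), we may shrink $T$ so that $\cY=\overline\cY$. Thus $h$ is finite.

Every point of $\cY_t$ over $y'$ is closed, and so equals $y$. The fiber of $h$ over $y'$ is unramified over $K$, and hence is $G_{y'}/G_y=\Spec K$. By Nakayama's lemma, the cokernel of $\oh_{\cY'}\to h_*\oh_\cY$ vanishes near $y'$. By (G2), it vanishes over a neighborhood of $t$.
\end{proof}

Let $\cY$ be a prebasin over $T$ and let $f\colon\cW\to\cX$ be a chart. For a $T$-scheme $T'$, let $E(\cY,\cW)(T')$ be the set of $\cX$-morphisms $h\colon\cY_{T'}\to\cW$ such that $\cY_{T'}\to\cW\times_ST'$ is a closed immersion. Each such $h$ induces a morphism $a\colon T'\to W$ on good moduli spaces.

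\begin{prop}\label{key}
With this notation, the following hold.
\begin{enumerate}[\upshape (i)]
\item The functor $E(\cY,\cW)$ is represented by a scheme that is \'etale and quasi-affine over $T$.
\item Let $(x,H)$ be the type of $\cY$ at $t\in T(K)$, and let $w\in\cW(K)$ be polystable with image $\bar w\in W(K)$. Evaluation at the polystable point identifies the $K$-points of $E(\cY,\cW)$ over $(t,\bar w)$ with
$$G_w(K)\backslash\{\alpha\colon x\xrightarrow{\sim}f(w)\ :\ \alpha H\alpha^{-1}=G_w\}.$$
\item If $\cY$ is a basin, then every $h\in E(\cY,\cW)(T')$ induces an isomorphism $\cY_{T'}\cong\cW\times_{W,a}T'$. In other words,
$$E(\cY,\cW)=T\times_{\Bas_\cX}W.$$
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{sections} to $\cP=\cY\times_\cX\cW$. The resulting scheme $P^\circ$ parametrizes all $\cX$-morphisms from $\cY$ to $\cW$. The universal one induces
$$h'\colon\cY_{P^\circ}\to\cW\times_WP^\circ.$$
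This is representable and unramified, because its composite with the map to $\cX\times_SP^\circ$ is. Its target is closed in $\cW\times_SP^\circ$. By Lemma \ref{closed}, $E(\cY,\cW)$ is the open subscheme of $P^\circ$ over which $h'$ preserves the polystable point and its stabilizer. This proves (i), and (ii) follows from the description of the points of $P^\circ$.

For (iii), assume that $T'=T$ is affine. Let $\cI$ be the ideal of $\cY$ in $\cW\times_ST$, so that $\cC_j=\cI/\cI^2$. Then $J=\Gamma(\cI)$ is the ideal of the graph of $a$ in $W\times_ST$. Hence $J\oh$ is the ideal of $\cY'=\cW\times_WT$. By exactness, $J$ surjects onto $\Gamma(\cI/\cI^2)$. These sections generate $\cI/\cI^2$, because $\cY$ is a basin. Therefore
$$\cI=J\oh+\cI^2.$$
So the ideal of $\cY$ in $\cY'$ equals its own square, and $\cY$ is open and closed in $\cY'$. It meets every fiber of $\cY'\to T$, and these fibers are connected. Thus $\cY=\cY'$.
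\end{proof}

\subsection*{Algebraicity}

\begin{thm}\label{algebraic}
The stack $\Bas_\cX$ is represented, on locally noetherian schemes, by a Deligne--Mumford stack $\cM_\cX$ that is locally of finite type over $S$ and has quasi-affine diagonal. The good moduli spaces of the charts form an \'etale atlas.
\end{thm}

\begin{proof}
Let $U=\coprod W$, where $\cW$ runs over a set of representatives of the charts. For a basin $\cY$ over $T$, Proposition \ref{key} shows that $T\times_{\Bas_\cX}U$ is a scheme \'etale over $T$. By Theorem \ref{slice}, every type of $\cY$ is also a type of some chart. So this scheme surjects onto $T$, by Proposition \ref{key}(ii).

Consequently $U\times_{\Bas_\cX}U\rightrightarrows U$ is an \'etale groupoid of schemes, and its quotient stack represents $\Bas_\cX$. The diagonal is quasi-affine because the schemes $E(\cW_1,\cW_2)$ are quasi-affine.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}}(i) {\it and} (ii).
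Let $(u,\Phi)\colon\cX^\sharp\to\cX\times_S\cM_\cX$ be the universal basin. It is affine and unramified, and $\Phi$ is a relative good moduli space. The pullback of $\cX^\sharp$ to the good moduli space $W$ of a chart is $\cW$, so $u$ is \'etale.

We check that $u$ is representable. Its relative inertia embeds in the pullback of the inertia of $\cM_\cX$, and so is unramified. It thus suffices to treat geometric points. Let $\theta$ be an automorphism of a basin $\cY$ over $K$ that fixes a point in some fiber of $j\colon\cY\to\cX_K$. The diagonal of $j$ is an open and closed immersion and $\cY$ is connected, so $\theta$ is the identity.

By Theorem \ref{slice}, every pair $(x,H)$ is the type of a basin over $K$. By Theorem \ref{algebraic}, every basin over $K$ is a fiber of a chart. Proposition \ref{key} then identifies the isomorphisms between basins of types $(x,H)$ and $(x',H')$ with
$$H'(K)\backslash\{\alpha\colon x\xrightarrow{\sim}x' : \alpha H\alpha^{-1}=H'\}.$$
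This proves (i). In (ii), the stack $\cW$ is a chart \'etale-locally on $W$. It is therefore a basin over $W$, and its classifying morphism is \'etale. \qed

\begin{remark}\label{base_change}
The definition of a basin shows that the formation of $\cM_\cX$ and $\cX^\sharp$ commutes with base change on $S$. Some hypothesis on the residue characteristics is needed for Theorem \ref{algebraic}: the stack $B\GL_2$ over $\ZZ$ has basins only in characteristic $0$.
\end{remark}

\section{Substacks and formal good moduli spaces}

\subsection*{Saturation}
Basins are the maximal prebasins, in the following sense.

\begin{prop}\label{saturation}
A prebasin $\cY$ over $T$ admits a closed immersion over $\cX_T$ into a basin, and this is unique up to unique isomorphism. The resulting morphism $T\to\cM_\cX$ sends $t$ to the type of $\cY$ at $t$, and $T\times_{\cM_\cX}W=E(\cY,\cW)$ for every chart $\cW$.
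\end{prop}

\begin{proof}
By Theorem \ref{slice} and Proposition \ref{key}, the schemes $E(\cY,\cW)$ form an \'etale covering of $T$. Over each of them, $\cY$ is closed in a pullback of $\cW$. So the required basin exists \'etale-locally, and by descent it suffices to prove uniqueness.

Let $\cY\subseteq\cY_1$ be a closed immersion into a basin. The two have the same types. By Proposition \ref{key}(ii), the restriction map
\begin{equation}\label{restriction}
E(\cY_1,\cW)\to E(\cY,\cW)
\end{equation}
is bijective on geometric points. Both sides are \'etale over $T$, so it is an isomorphism. This gives the last assertion of the proposition.

Let $\cY\subseteq\cY_2$ be a second such immersion. Two $\cX_T$-morphisms $\cY_1\to\cY_2$ that agree on $\cY$ agree on an open substack containing all polystable points, and hence everywhere. \'Etale-locally on $T$, we have $\cY_2=\cW\times_WT$ for a chart $\cW$. By \eqref{restriction}, the morphism $\cY\to\cW$ extends to $\cY_1$. By Proposition \ref{key}(iii), the extension gives an isomorphism $\cY_1\cong\cY_2$. These local isomorphisms glue by their uniqueness.
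\end{proof}

\begin{prop}\label{substacks}
An open (resp.\ closed) substack $\cZ\subseteq\cX$ induces an open (resp.\ closed) immersion $\cM_\cZ\to\cM_\cX$. Its image consists of the pairs $(x,H)$ with $x\in\cZ$. In the closed case, $\cM_\cZ\times_{\cM_\cX}W$ is the good moduli space of $\cW_\cZ=\cW\times_\cX\cZ$, for every chart $\cW$.
\end{prop}

\begin{proof}
If $\cZ$ is open, its basins are the basins of $\cX$ with image in $\cZ$. By (G2), this is an open condition, which can be tested on polystable points.

If $\cZ$ is closed, a basin $\cY$ of $\cZ$ is a prebasin of $\cX$. So Proposition \ref{saturation} defines a morphism $\cM_\cZ\to\cM_\cX$. The stack $\cW_\cZ$ is a chart of $\cZ$, its good moduli space $W_\cZ$ is closed in $W$, and $E(\cY,\cW)=E(\cY,\cW_\cZ)$. Therefore
$$\cM_\cZ\times_{\cM_\cX}W=\cM_\cZ\times_{\cM_\cZ}W_\cZ=W_\cZ.\qedhere$$
\end{proof}

\subsection*{Algebraization}
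Let $\cZ\subseteq\cX$ be a closed substack with a good moduli space $Z$, and let $\cZ_n$ be its $n$th infinitesimal neighborhood. As in \cite[Section 3]{local}, the \emph{formal good moduli space} along $\cZ$ is the direct limit of the good moduli spaces $Z_n$ of the $\cZ_n$. The proof below shows again that the $Z_n$ exist. For locally closed $\cZ$, one first shrinks $\cX$ so that $\cZ$ is closed.

\medskip\noindent{\it Proof of Theorem \ref{main}}(iii).
By Theorem \ref{main}(ii), the morphism $Z\to\cM_\cZ$ is \'etale. It sends a geometric point to $(z,G_z)$, where $z$ is the polystable point above it. By Theorem \ref{main}(i), it is fully faithful on geometric points, so it is an open immersion. Proposition \ref{substacks} now gives the first assertion.

Assume that $\cZ$ is closed. The closed substacks $\cM_{\cZ_n}\subseteq\cM_\cX$ all have the same support. Let $Z_n\subseteq\cM_{\cZ_n}$ be the open substack with support $|Z|$; it is an algebraic space. The universal basin over $Z_n$ is \'etale and representable over $\cZ_n$. By Proposition \ref{substacks}, its restriction to $\cZ$ is $\cZ$. It therefore equals $\cZ_n$, and $Z_n$ is the good moduli space of $\cZ_n$.

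It remains to compare the $Z_n$ with the infinitesimal neighborhoods of $Z$. We do this on a chart $\cW$, arguing as in \cite[Theorem 4.1]{ahr2}. Let $\cI$ be the ideal of $\cW_\cZ$. The ideal of $\cM_{\cZ_{n-1}}$ in $W$ is $J_n=\Gamma(\cW,\cI^n)$. By (G1), the graded ring $\bigoplus_nJ_n$ is finitely generated, say in degrees at most $d$. Then $J_{nd}\subseteq J_1^n\subseteq J_n$, so the two systems are cofinal. \qed

\begin{example}\label{no_tubular}
Let $C\subseteq\PP^2_\CC$ be a smooth cubic, with inclusion $i$, and let $C'\to C$ be a connected \'etale double cover. Let $F\to\PP^2$ be the \'etale algebraic space given by the sheaf $i_*C'$. \'Etale-locally, it consists of two copies of $\PP^2$ glued along the complement of $C$. The stack $\cX=[F/(\ZZ/2)]$ has affine diagonal and contains $C$ as a closed substack. We claim that there is no \'etale representable $\cW\to\cX$, an isomorphism over $C$, such that $\cW$ has a good moduli space. The argument is a Lefschetz argument in the style of \cite{hm}.

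Suppose that $\cW$ exists. The points of $C$ are polystable with trivial stabilizer. Applying Theorem \ref{luna} to affine schemes \'etale over $\cW$, we find a quasi-compact open $N\subseteq\cW$ containing $C$ that is an algebraic space. Let $N'$ be the connected component of $N\times_\cX F$ containing $C'$. It is \'etale over $\PP^2$ and carries a free involution over $\PP^2$, so its generic degree is even.

Let $\overline N$ be the normalization of $\PP^2$ in the function field of $N'$. The natural map $N'\to\overline N$ is unramified and dominant with normal target, so it is \'etale. The image of $C'$ is therefore open in the preimage $D\subseteq\overline N$ of $C$. It is also closed, and the ample divisor $D$ is connected. Hence $\overline N\to\PP^2$ is \'etale over $C$. By purity, its branch locus is empty or a curve, and it misses $C$. So the covering is \'etale and has degree $1$, a contradiction.
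\end{example}

\subsection*{Boundedness}
The remaining part of Theorem \ref{main} says that finitely many charts account for all pairs $(x,H)$.

\medskip\noindent{\it Proof of Theorem \ref{main}}(iv).
We must show that $\cM_\cX$ is quasi-compact. By Proposition \ref{substacks} and noetherian induction, we may replace $\cX$ by any nonempty open substack of $\cX_{\mathrm{red}}$. So we may assume that $\cX$ is a gerbe over an integral affine scheme $T$ of finite type over $S$ \cite[Th\'eor\`eme 11.5]{lmb}.

After shrinking $T$, there is a surjection $T'\to T$ of finite type, with $T'$ affine, such that $\cX\times_TT'=BG$ for a flat affine group scheme $G$. By \cite[IV.9.7.7]{ega}, we may also arrange that $G$ surjects onto a finite constant group $\Gamma$ with kernel $G^0$ having geometrically connected fibers. For a subgroup $\Delta\subseteq\Gamma$, let $G_\Delta\subseteq G$ be its preimage. Let $T_\Delta\subseteq T'$ be the largest open subscheme over which $BG_\Delta\to T'$ is a good moduli space.

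We claim that $T_\Delta$ contains every geometric point $t$ at which $G_\Delta$ is linearly reductive. Apply Theorem \ref{slice} to $BG_\Delta$ and the full stabilizer at $t$. This gives a chart $[V/G_\Delta]$, where $V\to T'$ is affine and \'etale and has a fixed point over $t$. The group $G^0$ acts trivially on $V$, so the fixed locus $V^\Delta$ is open and closed. Hence $V^\Delta\times_{T'}BG_\Delta$ is cohomologically affine, and the claim follows by \'etale descent.

Over $T_\Delta$, the morphism $BG_\Delta\to\cX\times_ST_\Delta$ is finite \'etale onto a closed substack, so it is a prebasin. By the claim, every pair $(x,H)$ is a type of one of these finitely many prebasins. By Proposition \ref{saturation}, the noetherian scheme $\coprod_\Delta T_\Delta$ surjects onto $\cM_\cX$. \qed

\section{Zariski-local existence of good moduli spaces}\label{zariski}

\subsection*{Independent sets}
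Since $u$ is \'etale and representable, the diagonal is an open substack of $\cX^\sharp\times_\cX\cX^\sharp$.

\begin{defn}\label{independent}
A subset $C\subseteq|\cM_\cX|$ is \emph{independent} if its points have trivial automorphism groups, and every point of $\cX^\sharp\times_\cX\cX^\sharp$ whose two projections lie over $C$ belongs to the diagonal.
\end{defn}

An open substack $N\subseteq\cM_\cX$ is independent exactly when it is an algebraic space and $\Phi^{-1}(N)\to\cX$ is an open immersion. By Theorem \ref{main}, the open substacks of $\cX$ with a good moduli space thus correspond to the independent open subsets of $|\cM_\cX|$.

\begin{lem}\label{shrink}
Let $b_1,b_2\colon\cB\to\cN$ be morphisms of noetherian stacks, and let $m\in|\cN|$. Suppose that no point of $\cB$ is sent to a generization of $m$ by both morphisms. Then $b_1^{-1}(\cN')\cap b_2^{-1}(\cN')=\emptyset$ for some open neighborhood $\cN'$ of $m$.
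\end{lem}

\begin{proof}
For each generic point of $\cB$, choose an image that is not a generization of $m$, and remove its closure from $\cN$. The intersection in question is then open and contains no generic point.
\end{proof}

\noindent{\it Proof of Theorem \ref{local_thm}}(i).
If $\xi$ is polystable in an open substack with good moduli space $N$, then $N$ is an independent open subset containing $m$. Conversely, suppose that the generizations of $m$ are independent, and let $\cN$ be a quasi-compact open neighborhood of $m$. Apply Lemma \ref{shrink} to the complement of the identity in the inertia of $\cN$, and to the complement of the diagonal in $\Phi^{-1}(\cN)\times_\cX\Phi^{-1}(\cN)$. We obtain an independent open neighborhood of $m$. The polystable point over $m$ maps to $\xi$. \qed

\subsection*{The valuative criterion}
The roles of the two test stacks below are modeled on \cite{ahh}.

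\begin{lem}\label{lift}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field, and let $\Sigma$ be $\Theta_R$ or $\ST_R$. A morphism $\psi\colon\Sigma\to\cX$ lifts to every chart whose image contains $\psi(0)$.
\end{lem}

\begin{proof}
The morphism $\Sigma\times_\cX\cW\to\Sigma$ is affine and \'etale. It is stabilizer preserving at every point over $0$, because $\GG_m$ is connected. So the \'etale $R$-scheme $P^\circ$ of Lemma \ref{sections} has a nonempty closed fiber, and hence a section.
\end{proof}

\noindent{\it Proof of Theorem \ref{local_thm}}(ii).
Suppose that $\xi$ is polystable in an open substack $\cU$ with a separated good moduli space $\phi\colon\cU\to U$. Morphisms from $\Theta_R\smallsetminus0$ and $\ST_R\smallsetminus0$ to $\cU$ extend over $0$ \cite[Section 3 and Theorem 5.4]{ahh}. The composite of the extension with $\phi$ factors through $\Spec R$. Since $\cX_\xi$ is the preimage of the set of generizations of $\phi(\xi)$, the condition of the theorem holds.

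Now assume that condition. Choose a chart $f\colon\cW\to\cX$ that is an isomorphism over the residual gerbe of $\xi$, such that the point $w$ over $\xi$ is polystable. Let $\cW_w$ be the set of generizations of $w$, so that $f(\cW_w)=\cX_\xi$. Below, $R$ and $L$ are always as in (V2). Since $f$ is \'etale, a morphism $\Spec R\to\cX$ sending the closed point to $\xi$ has at most one lift to $\cW$.

\smallskip
\emph{Step 1: $f$ is stabilizer preserving on $\cW_w$.} Let $y\in\cW(F)$ lie in $\cW_w$, with $F$ as in (V2), and let $\alpha$ be an automorphism of $f(y)$. Extend $y_L$ to a morphism $\gamma\colon\Spec R\to\cW$ with closed point $w$. Glue two copies of $f\gamma$ by $\alpha$ to get a morphism $\ST_R\smallsetminus0\to\cX$ with image in $\cX_\xi$. It extends to $\ST_R$ by hypothesis, and the extension lifts to $\cW$ by Lemma \ref{lift}. By uniqueness, the lift restricts to $\gamma$ on both copies of $\Spec R$. So $\alpha_L$ comes from an automorphism of $y_L$. Thus the open immersion $I_\cW\to I_\cX\times_\cX\cW$ of inertia stacks is surjective over $\cW_w$.

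\smallskip
Let $\cP=\cW\times_\cX\cW$, and let $\cP_w\subseteq|\cP|$ be the set of points whose two projections lie in $\cW_w$.

\smallskip
\emph{Step 2: every point of $\cP_w$ specializes to a point of $\cP_w$ whose two projections are polystable.} Let $p=(y_1,y_2,\alpha)$ be a point of $\cP_w$, and suppose that $y_1$ is not polystable. By (V1), there is a morphism $\lambda\colon\Theta_F\to\cW$ degenerating $y_1$ to the polystable point of its fiber. We may assume that $p$ and $\lambda$ are defined over a field $F$ as in (V2). Extend $(y_2)_L$ to $\gamma\colon\Spec R\to\cW$ with closed point $w$.

Gluing $f\lambda_L$ to $f\gamma$ by $\alpha$ gives a morphism $\Theta_R\smallsetminus0\to\cX$ with image in $\cX_\xi$. As before, it extends to $\Theta_R$ and lifts to $\cW$, and the lift restricts to $\gamma$ on $\Spec R$. Its restriction to $\Theta_L$, together with $\lambda_L$, defines a morphism $\Theta_L\to\cP$ sending $1$ to $p$. The image of $0$ is a specialization of $p$. It lies in $\cP_w$, since both maps $\Theta_L\to W$ are constant. By (G2), its stabilizer has larger dimension than that of $p$. The same construction applies if $y_2$ is not polystable. Stabilizer dimensions on $\cP$ are bounded, so the process terminates.

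\smallskip
\emph{Step 3: existence.} Let $\bar w\in W$ be the image of $w$. Generizations of $m$ lift to generizations of $\bar w$. By Step 1, they have types $(x,G_x)$, and so have trivial automorphism groups. By Step 1 and Proposition \ref{key}, a point of $\cP_w$ with polystable projections comes from an isomorphism of basins. It therefore lies in the open substack $\cW\times_{\cX^\sharp}\cW$ of $\cP$. By Step 2, all of $\cP_w$ lies in this open substack. Hence the generizations of $m$ are independent. By part (i), there is a quasi-compact open $N\subseteq\cM_\cX$ containing $m$ that is the good moduli space of an open substack $\cU\subseteq\cX$.

\smallskip
\emph{Step 4: separatedness.} By Zariski's Main Theorem, the diagonal of $N$ factors as a dense open immersion $N\subseteq\overline N$ followed by a finite morphism $\overline N\to N\times_SN$. By Lemma \ref{shrink}, it suffices to show that no point $\beta\in\overline N\smallsetminus N$ has both projections generizing $m$.

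Suppose that $\beta$ is such a point. Choose $\eta\in N$ specializing to $\beta$ in $\overline N$, and a point $y$ of $\cU$ over $\eta$. The stack $\cV=\overline N\times_{N\times_SN}(\cU\times_S\cU)$ is universally closed over $\overline N$, so $(\eta,y,y)$ specializes to a point over $\beta$. Realize this specialization by (V2). We get two morphisms $\gamma_1,\gamma_2\colon\Spec R\to\cU$ that agree over $L$ and have image in $\cX_\xi$.

They glue and extend to a morphism $\ST_R\to\cU$, whose composite to $N$ factors through $\Spec R$. Hence $\gamma_1$ and $\gamma_2$ induce the same morphism $\Spec R\to N$. As $\overline N$ is separated over $N\times_SN$, this morphism coincides with the given morphism $\Spec R\to\overline N$. So $\beta\in N$, a contradiction. \qed

\section{Deformation of proper good moduli spaces}\label{deformation}

Theorem \ref{main} turns the problem of deforming a good moduli space into a problem about a non-separated Deligne--Mumford stack. We solve that problem first.

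\subsection*{Proper spaces \'etale over a Deligne--Mumford stack}
Over a complete local base, the next proposition can be deduced from the non-separated existence theorem of Hall and Rydh \cite{hr}. We give a direct proof for henselian pairs. Like theirs, it starts from the non-separated Chow lemma of \cite{rg}.

\begin{prop}\label{core}
Let $(S,S_0)$ be any noetherian affine henselian pair. Let $\cM$ be a Deligne--Mumford stack, locally of finite type over $S$, with quasi-compact and separated diagonal. Restriction to $S_0$ is an equivalence between
\begin{enumerate}[\upshape (a)]
\item algebraic spaces that are \'etale over $\cM$ and proper over $S$, and
\item algebraic spaces that are \'etale over $\cM_0$ and proper over $S_0$.
\end{enumerate}
\end{prop}

\begin{proof}
We use two consequences of proper base change and of Gabber's theorem \cite{gabber}; see \cite[Tags 0A0C and 0GS2]{stacks}. First, if $N$ is proper over $S$, then an \'etale sheaf of sets has the same sections over $N$ as over $N_0$. (For algebraic spaces, this follows from the case of schemes by passing to a finite covering.) Second, a projective $S$-scheme $P$ has the same finite \'etale coverings as $P_0$. An $\cM$-morphism $N\to N'$ is a section of the \'etale morphism $N\times_\cM N'\to N$, so the first fact gives full faithfulness.

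Let $N_0\to\cM_0$ be as in (b). We may assume that $\cM$ is quasi-compact. We claim that there is a proper surjection $M'\to\cM$ from a scheme that admits an \'etale morphism to a projective $S$-scheme $P$. By \cite[Th\'eor\`eme 16.6]{lmb}, $\cM$ has a finite covering by a scheme, so it suffices to prove the claim for an integral scheme $M$. Cover $M$ by finitely many nonempty affine opens $V_i$, and embed each as an open subscheme of a projective $S$-scheme $P_i$. Let $V=\bigcap V_i$, let $P$ be the closure of $V$ in $\prod_SP_i$, and let $M'$ be the closure of $V$ in $M\times_SP$. Over $V_i$, the scheme $M'$ is the graph of the projection $P\times_{P_i}V_i\to V_i$. So $M'\to P$ is a local isomorphism, which proves the claim.

The space $N_0'=N_0\times_\cM M'$ is proper over $S_0$ and \'etale over $P_0$, hence finite \'etale over $P_0$. Extend it to a finite \'etale covering $N'\to P$. By full faithfulness for sections, the $P$-morphism $N_0'\to M'$ extends to a $P$-morphism $N'\to M'$, which is necessarily \'etale.

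The two pullbacks of $N'$ to $M'\times_\cM M'$ are proper over $S$ and are identified over $S_0$. By full faithfulness, this identification extends uniquely over $S$, and it satisfies the cocycle condition on $M'\times_\cM M'\times_\cM M'$. \'Etale sheaves descend effectively along proper surjections \cite[VIII.9.4]{sga4}. Applying this on an \'etale atlas of $\cM$, we get a representable \'etale morphism $N\to\cM$ that restricts to $N_0$ and satisfies $N\times_\cM M'=N'$.

This morphism is quasi-compact and quasi-separated, as one checks after base change to $M'$. Since $N'\to N$ is proper and surjective, $N$ is universally closed over $S$. The composite
$$N'\to N'\times_SN'\to N\times_SN$$
is proper, so the diagonal of $N$ is universally closed, and hence finite. Thus $N$ is a proper Deligne--Mumford stack. The locus where its finite unramified inertia is nontrivial is closed and misses $N_0$. Every closed point of $S$ lies in $S_0$, so this locus is empty, and $N$ is an algebraic space.
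\end{proof}

\noindent{\it Proof of Theorem \ref{deform_thm}}(i).
Let $U_0$ be the good moduli space of $\cU_0$. By Theorem \ref{main} and Remark \ref{base_change}, it is open in $(\cM_\cX)_0$, and $\cU_0=U_0\times_{\cM_\cX}\cX^\sharp$. Apply Proposition \ref{core} over the henselization of $S$ along $S_0$. The henselization is the limit of the affine \'etale neighborhoods of $S_0$, and all the data are of finite presentation. So, after replacing $S$ by such a neighborhood, $U_0$ extends to an algebraic space $U$ that is proper over $S$ and \'etale over $\cM_\cX$. Set
$$\cU=U\times_{\cM_\cX}\cX^\sharp.$$
This stack is \'etale and representable over $\cX$, restricts to $\cU_0$, and has good moduli space $U$.

By Theorem \ref{main}(ii), every extension arises in this way from its good moduli space. Uniqueness therefore follows from the full faithfulness in Proposition \ref{core}. \qed

\subsection*{Deforming open substacks}

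\begin{defn}\label{convex}
An open substack $\cU_0\subseteq\cX_0$ is \emph{convex} if every morphism $[\Spec(K[\sigma,\tau]/(\sigma\tau))/\GG_m]\to\cX_0$ that sends the two open points into $\cU_0$ factors through $\cU_0$.
\end{defn}

\noindent{\it Proof of Theorem \ref{deform_thm}}(ii).
Write $f\colon\cU\to\cX$, and let $\cB$ be the closed complement of the diagonal in the noetherian stack $\cU\times_\cX\cU$. An \'etale monomorphism is an open immersion. So it suffices to show that the closure of the image of $\cB$ in $S$ misses $S_0$.

Suppose not. Since $\cU\times_S\cU\to S$ is closed, there is a point $\beta\in\cB$ whose image in $\cU\times_S\cU$ specializes to a point over $S_0$. By (V2), there are morphisms $\gamma_1,\gamma_2\colon\Spec R\to\cU$ with closed points in $\cU_0$, and an isomorphism $\alpha\colon(f\gamma_1)_L\cong(f\gamma_2)_L$, that together represent $\beta$. By S-completeness, these data extend to a morphism $\psi\colon\ST_R\to\cX$. By convexity, $\psi(0)\in\cU_0$.

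The pullbacks of $\cU$ to affine schemes \'etale over $U$ are charts, so $\psi$ lifts to $\cU$ by Lemma \ref{lift}. On the $i$th copy of $\Spec R$, this lift and $\gamma_i$ are two lifts of $f\gamma_i$. They agree at the closed point, because $\cU_0\to\cX_0$ is a monomorphism. As $f$ is \'etale, they agree. So $\alpha$ comes from an isomorphism in $\cU$, and $\beta$ lies on the diagonal, a contradiction. \qed

\medskip\noindent{\it Proof of Corollary \ref{sheaves}.}
We may assume that $S$ is affine. The stack $\Coh(Y/S)$ of flat families of coherent sheaves is algebraic and locally of finite type, with affine diagonal \cite[Tags 08WC and 0DLY]{stacks}. It is S-complete \cite[Section 7]{ahh}: two $R$-flat sheaves $E$ and $E'$ with the same generic fiber extend over $\ST_R$ to the graded module $\bigoplus_n(E\cap\varpi^nE')$. The semistable sheaves on $Y_s$ with Hilbert polynomial $P$ form an open substack with a projective good moduli space \cite{simpson,good}. By Theorem \ref{deform_thm}, it remains to check convexity.

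A morphism as in Definition \ref{convex} gives semistable sheaves $E$ and $E'$, together with filtrations that have the same graded pieces $F_i$ in opposite orders. The closed point maps to $\bigoplus_iF_i$. For each $n$, we get subsheaves of $E$ and $E'$ with Hilbert polynomials $\sum_{i\ge n}P(F_i)$ and $\sum_{i<n}P(F_i)$.

Let $r$ denote the multiplicity in dimension $\deg P$. By semistability, each of these subsheaves $A$ satisfies $P(A)\le r(A)P/r(E)$. The two inequalities add up to $P\le P$, so both are equalities. Thus every nonzero step in the filtration of $E$ has the same reduced Hilbert polynomial as $E$. Hence every nonzero $F_i$ is semistable with that reduced Hilbert polynomial, and so is $\bigoplus_iF_i$. \qed

\begin{remark}
In Theorem \ref{deform_thm}(i), one cannot ask for an open immersion. Let $C'\to C$ be a connected \'etale double cover of a complex elliptic curve, and let $S=\bA^1$ and $S_0=\{0\}$. Let $\cX$ be the algebraic space $i_*C'$ over $C\times S$, where $i$ is the inclusion of $C\times S_0$. The extension of $\cU_0=\cX_0=C'$ is $C'\times S$, which has generic degree $2$ over $\cX$.

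The same phenomenon occurs for sheaves. Pagani and Tommasi \cite{pt} found fine compactified Jacobians of nodal curves that are not smoothable as open subspaces of the moduli of simple sheaves. Theorem \ref{deform_thm} shows that they nevertheless extend to every smoothing, as proper spaces \'etale over that moduli space.
\end{remark}

\begin{thebibliography}{99}

\bibitem{quotient} J.~Alper, \emph{On the local quotient structure of Artin stacks}, J. Pure Appl. Algebra \textbf{214} (2010); arXiv:0904.2050.

\bibitem{local} J.~Alper, \emph{Local properties of good moduli spaces}, Tohoku Math. J. \textbf{64} (2012); arXiv:0904.3358.

\bibitem{good} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013).

\bibitem{afs} J.~Alper, M.~Fedorchuk and D.~I.~Smyth, \emph{Second flip in the Hassett--Keel program: existence of good moduli spaces}, Compos. Math. \textbf{153} (2017).

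\bibitem{ahr1} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020).

\bibitem{ahr2} J.~Alper, J.~Hall and D.~Rydh, \emph{The \'etale local structure of algebraic stacks}, arXiv:1912.06162 (version of March 2025).

\bibitem{ahhr} J.~Alper, D.~Halpern-Leistner, J.~Hall and D.~Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, arXiv:2205.08623.

\bibitem{ahh} J.~Alper, D.~Halpern-Leistner and J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. \textbf{234} (2023).

\bibitem{ak} A.~Altman and S.~Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. \textbf{35} (1980).

\bibitem{sga4} M.~Artin, A.~Grothendieck and J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas} (SGA 4), Lecture Notes in Math. 269, 270, 305, Springer, 1972--1973.

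\bibitem{dn} R.~Dervan and P.~Naumann, \emph{Moduli of polarised manifolds via canonical K\"ahler metrics}, arXiv:1810.02576.

\bibitem{gabber} O.~Gabber, \emph{Affine analog of the proper base change theorem}, Israel J. Math. \textbf{87} (1994).

\bibitem{ega} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique}, Publ. Math. IH\'ES, 1960--1967.

\bibitem{hr} J.~Hall and D.~Rydh, \emph{The Hilbert stack}, Adv. Math. \textbf{253} (2014).

\bibitem{hm} H.~Hironaka and H.~Matsumura, \emph{Formal functions and formal embeddings}, J. Math. Soc. Japan \textbf{20} (1968).

\bibitem{lmb} G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem{pt} N.~Pagani and O.~Tommasi, \emph{Geometry of genus one fine compactified universal Jacobians}, arXiv:2012.09142.

\bibitem{rg} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971).

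\bibitem{rydh} D.~Rydh, \emph{A generalization of Luna's fundamental lemma for stacks with good moduli spaces}, arXiv:2008.11118.

\bibitem{simpson} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES \textbf{79} (1994).

\bibitem{stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
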